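\documentclass[10pt, leqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{3pt}{}
\titleformat{\subsection}[block]{\scshape\filcenter}{\thesubsection.}{3pt}{}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\mathrm{av}}
\DeclareMathOperator*{\mean}{mean}

\title{\large\textbf{ROTATIONAL SYMMETRY OF ANCIENT RICCI FLOWS ASYMPTOTIC TO GENERALIZED CYLINDERS}}
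\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brendle and Naff proved that a noncompact ancient $\kappa$-solution which is strictly PIC2 and uniformly PIC is rotationally symmetric. Such a solution is asymptotic to $S^{n-1}\times\R$. We show that every ancient $\kappa$-solution, compact or not, which is asymptotic to $S^{m_1}\times\dots\times S^{m_l}\times\R^k$ is invariant under $SO(m_1+1)\times\dots\times SO(m_l+1)$. This covers all cylinders $S^m\times\R^k$ in all dimensions. In dimension four, it follows that every simply connected, strictly PIC2 ancient $\kappa$-solution is $SO(3)$-symmetric.
\end{abstract}

\section{Introduction}

Perelman \cite{Per02} showed that singularities of the three-dimensional Ricci flow are modeled on noncollapsed ancient solutions with nonnegative curvature. A central step in the classification of these solutions is the proof that they are rotationally symmetric. This is due to Brendle \cite{Bre20} in the noncompact case; Bamler and Kleiner \cite{BK21} gave another proof. In this paper we study the same question in higher dimensions, for the following class of flows.

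\begin{definition}\label{def:kappa}
An \emph{ancient $\kappa$-solution} is a complete, connected, nonflat Ricci flow $(M^n,g(t))$, $t\in(-\infty,0]$, which has bounded, nonnegative sectional curvature, is $\kappa$-noncollapsed on all scales, and satisfies the trace Harnack inequality
\[
\partial_tR+2\langle\nabla R,v\rangle+2\Ric(v,v)\ge0\quad\text{for all tangent vectors } v.
\]
\end{definition}

The Harnack inequality is automatic if the flow is weakly PIC2 \cite{Bre09}, and in particular if the curvature operator is nonnegative. It is also automatic for steady gradient solitons. The definition used by Brendle and Naff is more restrictive, since it requires the flow to be both weakly PIC2 and uniformly PIC. Their main result reads as follows.

\begin{theorem}[\cite{BN23}]\label{thm:BN}
Let $n\ge4$. A noncompact $n$-dimensional ancient $\kappa$-solution which is strictly PIC2 and uniformly PIC is rotationally symmetric.
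\end{theorem}

The compact case was settled in \cite{BDNS23}. Cho and Li \cite{CL23}, and in all dimensions Brendle and Tsiamis \cite{BT26}, showed that noncompact, noncollapsed, uniformly PIC ancient solutions are automatically weakly PIC2 with bounded curvature. Hebbar \cite{Heb26} showed that a $\kappa$-solution with nonnegative curvature operator and asymptotic shrinker $S^{n-1}\times\R$ is uniformly PIC. In all of these results, the asymptotic shrinker has at most one flat direction.

Without the uniform PIC condition there are many more solutions, and they need not be $SO(n)$-symmetric. Examples include the steady solitons of Lai \cite{Lai24} and the ovals of Haslhofer \cite{Has24} and Bamler--Lai \cite{BL26}. For solutions asymptotic to $S^m\times\R^k$ with $k\ge2$, we know of two cases in which symmetry has been proved. First, Fang \cite{Fan26} showed that four-dimensional noncollapsed steady solitons with positive curvature operator are $O(3)$-symmetric. Deng \cite{Den26} extended this to nonnegative sectional curvature and classified these solitons. Second, Bamler and Lai \cite{BL26} showed that the deviation from the cylinder is dominated by either a linear or a quadratic mode, and that in the linear case a $\kappa$-solution with nonnegative curvature operator is a Bryant soliton times $\R^{k-1}$. In the quadratic case, symmetry has been taken as a hypothesis; see for instance \cite{DDSZ26}.

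Our main result gives the symmetry in every dimension and for every $k$. It also allows several spherical factors. Asymptotic shrinkers are defined in Section \ref{sec:shrinkers}.

\begin{theorem}\label{main}
Let $N=S^{m_1}\times\dots\times S^{m_l}$ be a product of round spheres with $m_j\ge2$, and let $k\ge0$. Let $(M,g(t))$ be an ancient $\kappa$-solution all of whose asymptotic shrinkers are isometric to $N\times\R^k$. Then
\[
G=SO(m_1+1)\times\dots\times SO(m_l+1)
\]
acts effectively on $M$, by isometries of every metric $g(t)$, with principal orbit $N$.
\end{theorem}

On an open dense set, the metric is therefore locally a multiply warped product with round fibers over a $k$-dimensional base. If $l=1$, or if the flow is weakly PIC2, it suffices to assume that \emph{one} asymptotic shrinker is $N\times\R^k$ (Lemma \ref{lem:unique}). In particular:

\begin{corollary}\label{cor:cyl}
An ancient $\kappa$-solution which has $S^m\times\R^k$ as an asymptotic shrinker is $SO(m+1)$-symmetric, with principal orbit $S^m$.
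\end{corollary}

The case $k=1$ contains Theorem \ref{thm:BN}, because the asymptotic shrinker there is $S^{n-1}\times\R$ (see Theorem A.1 and the proof of Lemma A.8 in \cite{BN23}). In dimension four no asymptotic hypothesis is needed.

\begin{corollary}\label{cor:four}
Let $(M^4,g(t))$ be a strictly PIC2 ancient $\kappa$-solution; for example, one with positive curvature operator. Then $SO(3)$ acts isometrically on its universal cover, with principal orbit $S^2$.
\end{corollary}

This symmetry is predicted by Haslhofer's conjectural list of four-dimensional $\kappa$-solutions \cite{Has24}. The examples above show that $SO(3)$ cannot be replaced by $SO(4)$. We do not prove the conjectured classification itself. For $n\ge5$, we also do not treat asymptotic shrinkers which have a nonspherical compact factor or which are not simply connected.

Section 2 collects known facts and compares our method with that of \cite{Bre20,BN23}. Section 3 contains the main new ingredient, a weighted estimate for the parabolic Lichnerowicz equation on an arbitrary ancient $\kappa$-solution. Because of it, we never need to know what the flow looks like outside its cylindrical region. In Section 4 we study the same equation on $N\times\R^k$. In Section 5 we prove a symmetry improvement theorem, and in Section 6 we iterate it. Appendix A contains the facts about asymptotic shrinkers that we need.

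For the mean curvature flow the corresponding theory is further advanced. Zhu \cite{Zhu22} proved $SO(2)$-symmetry for translators arising as mean convex singularity models in $\R^4$, and Bamler and Lai \cite{BL25} have classified all ancient asymptotically cylindrical flows.

\section{Preliminaries}

\subsection{Definitions}

Our sign convention is that $\Rm(v,w,v,w)$ is the sectional curvature for orthonormal $v,w$. A metric is weakly (strictly) PIC2 if its complex sectional curvature is nonnegative (positive). We write $d_t$ and $B_t$ for distances and balls with respect to $g(t)$, and $\Box=\partial_t-\Delta$. Inequalities between symmetric $(0,2)$-tensors are inequalities of quadratic forms. On an ancient $\kappa$-solution, $0\le\Ric\le Rg$, the function $R(x,t)$ is nondecreasing in $t$, and distances are nonincreasing in $t$.

\subsection{Asymptotic Shrinkers}\label{sec:shrinkers}

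Let $(M,g(t))$ be an ancient $\kappa$-solution. Fix $x_0\in M$, let $\ell$ be the reduced distance from $(x_0,0)$, and for $t<0$ let $p_t$ be a minimum point of $\ell(\cdot,t)$. The following results are due to Perelman \cite[Sections 7.2, 9.5, 11.2]{Per02}; see also \cite{KL08}. Their proofs use only the properties in Definition \ref{def:kappa} (compare \cite{MZ21} and \cite[Section 10]{CMZ21}).

\begin{proposition}\label{prop:perelman}
\begin{enumerate}
\item[(i)] There is $C_0=C_0(n)$ such that $|t|\,R(x,t)\le C_0\big(1+|t|^{-1/2}d_t(p_t,x)\big)^2$.
\item[(ii)] If $t_\nu\to-\infty$, a subsequence of the pointed flows $(M,|t_\nu|^{-1}g(|t_\nu|t),p_{t_\nu})$, $t<0$, converges smoothly to a nonflat gradient shrinking soliton. The rescaled functions $\ell$ converge locally uniformly to its normalized potential. For each $t<0$, the points $p_{|t_\nu|t}$ subconverge to a minimum point of the potential.
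\item[(iii)] The conjugate heat kernel based at $(x_0,0)$ is at least $(4\pi|t|)^{-n/2}e^{-\ell}$.
\end{enumerate}
\end{proposition}

A limit as in (ii) is called an \emph{asymptotic shrinker}.

\subsection{The Parabolic Lichnerowicz Equation}

For a symmetric $(0,2)$-tensor $h$, put $\Rm(h)_{ik}=R_{ijkl}h^{jl}$ and
\[
\cP h:=\partial_th-\Delta_Lh=D_th-\Delta h-2\Rm(h).
\]
Here $\Delta_L$ is the Lichnerowicz Laplacian and $D_t$ is the covariant time derivative, so that $D_tg=0$. For any function $u$,
\begin{equation}\label{eq:basic}
\cP\,\Ric=0,\qquad \cP(ug)=(\Box u)\,g-2u\,\Ric .
\end{equation}
Since the sectional curvature is nonnegative, $h\ge0$ implies $\Rm(h)\ge0$. Hence, on an ancient $\kappa$-solution, the equation $\cP h=0$ has a unique bounded solution for bounded initial data, and it preserves inequalities between bounded solutions. We measure solutions against the positive definite tensor
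\[
\Theta(t):=g(t)+2|t|\,\Ric_{g(t)} .
\]

We call a vector field \emph{bounded} if it and each of its covariant derivatives are bounded. This property is preserved by the equation
\begin{equation}\label{eq:vector}
\partial_tV=\Delta V+\Ric(V).
\end{equation}
If $V$ solves \eqref{eq:vector} and $h=\Lie_Vg$, then (see \cite[Section 2.2]{BN23})
\begin{equation}\label{eq:lie}
\cP h=0,\qquad \partial_tV=\operatorname{div}h-\tfrac12\nabla\operatorname{tr}h .
\end{equation}

\subsection{Differences from the Uniformly PIC Case}

The basic scheme is that of Brendle \cite{Bre20} and Brendle--Naff \cite{BN23}. One evolves approximate Killing fields by \eqref{eq:vector}, analyzes their Lie derivatives on the cylinder, and removes the non-decaying modes with the help of the Lie algebra structure and of conformal vector fields. The use of $\Ric$ as a barrier also comes from there; see \cite[Appendix B]{BN23} and its precursor \cite{AC05}. There are three main differences.
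\begin{enumerate}
\item Our vector fields are global, and their error may grow like the sixth power of the distance. We therefore need no approximate symmetry outside the cylindrical region, and no description of the caps.
\item Proposition \ref{prop:weighted} replaces the analysis of the caps. It shows that the weighted error contracts at large distances.
\item If $l\ge2$, there are non-decaying modes which are neither symmetric nor induced by diffeomorphisms. We exclude them by using the sign of the curvature of planes tangent to two different spheres.
\end{enumerate}

\section{A Weighted Estimate for the Parabolic Lichnerowicz Equation}

In this section $(M,g(t))$ is an arbitrary ancient $\kappa$-solution, and $C_0$ is the constant in Proposition \ref{prop:perelman}.

\begin{proposition}\label{prop:weighted}
Let $\Lambda\ge2$, and let $p\in M$ be a point such that
\begin{equation}\label{eq:quad}
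R(\cdot,-1)\le C_0(1+d_{-1}(p,\cdot))^2 .
\end{equation}
Let $h$ be a bounded solution of $\cP h=0$ on $M\times[-\Lambda,-1]$ with
\[
\pm h(-\Lambda)\le\big(1+\Lambda^{-1/2}d_{-\Lambda}(p,\cdot)\big)^6\,\Theta(-\Lambda).
\]
Then, for all $t\in[-\Lambda,-1]$,
\[
\pm h(t)\le\big(C_1+C\Lambda^{-2}d_t(p,\cdot)^6\big)\,\Theta(t),
\]
where $C_1=C_1(n,\kappa,\Lambda)$ and $C$ is an absolute constant.
\end{proposition}

At distance $r$ from $p$, the zeroth order term of $\cP$ can be of size $r^2$. It could therefore amplify a solution by a factor $e^{Cr^2}$, which competes with the Gaussian decay of the heat kernel. To win this competition we construct a strict supersolution.

Let $Q_{t,s}$ be the solution operator of the equation $(D_t-\Delta)h=0$ on bounded symmetric $(0,2)$-tensors. It preserves inequalities. Since $(D_t-\Delta)\Ric=2\Rm(\Ric)\ge0$, we have $0\le Q_{t,s}\Ric(s)\le\Ric(t)$. For $\theta>0$ define
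\[
H_\theta(t):=\int_{-\infty}^te^{-\theta(t-s)}\,Q_{t,s}\Ric(s)\,ds .
\]
Then $H_\theta$ increases as $\theta$ decreases, and
\begin{equation}\label{eq:H}
(D_t-\Delta)H_\theta=\Ric-\theta H_\theta,\qquad 0\le H_\theta\le\theta^{-1}\Ric .
\end{equation}
By the maximum principle, $H_\theta$ is the only bounded ancient solution of this equation.

\begin{lemma}\label{lem:diverge}
If $\Ric(v,v)>0$ at $(x,0)$, then $\Rm(H_\theta)(v,v)\to\infty$ at $(x,0)$ as $\theta\to0$.
\end{lemma}

\begin{proof}
The form $\Rm(v,\cdot,v,\cdot)$ is nonnegative and nonzero. Let $w$ be a unit eigenvector with eigenvalue $c>0$. Then $\Ric(w,w)>0$ and $\Rm(H_\theta)(v,v)\ge cH_\theta(w,w)$. It suffices to show that $H_\theta(w,w)\to\infty$.

We pass to the universal cover. The holonomy group does not depend on time \cite{Kot14}. Hence the flow is a product of a Euclidean space and of nonflat flows which are irreducible at all times, and $H_\theta$ is the direct sum of the corresponding tensors on the factors. The vector $w$ has a nonzero component $w_1$ in some nonflat irreducible factor $M_1$. We work on $M_1$ from now on.

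Let $P(t)\ge0$, $t<0$, be the kernel defined by $(Q_{0,t}h)(w_1,w_1)=\int_{M_1}\langle P(t),h\rangle\,d\mathrm{vol}_{g(t)}$. It solves $-D_tP=\Delta P-RP$, and its trace is a positive multiple of the conjugate heat kernel. By Hamilton's strong maximum principle \cite[Section 8]{Ham86}, the rank of $P(t)$ is constant in space and does not decrease as $t$ decreases. Moreover, the null space is parallel on time intervals where the rank is constant. Since $M_1$ is irreducible, $P(-1)$ is positive definite.

By Lemma \ref{lem:integral}, $\operatorname{tr}H_\theta(y,-1)\uparrow\infty$ for every $y\in M_1$. Monotone convergence gives
\[
H_\theta(w_1,w_1)\ge e^{-\theta}\int_{M_1}\langle P(-1),H_\theta(-1)\rangle\,d\mathrm{vol}_{g(-1)}\to\infty. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:uniform}
Given $A>0$, there are $\theta>0$ and $L<\infty$, depending only on $n,\kappa,A$, with the following property. If $R(\cdot,t)\le1$ on $B_t(x,L)$, then $\Rm(H_\theta)\ge A\,\Ric-g$ at $(x,t)$.
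\end{lemma}

\begin{proof}
Suppose not. After a time shift, we find counterexamples $(M_\nu,g_\nu(t),x_\nu)$ at time $0$, with $\theta_\nu\to0$ and $L_\nu\to\infty$, and unit vectors $v_\nu$ such that
\[
0\le\Rm(H^{\nu}_{\theta_\nu})(v_\nu,v_\nu)<A\,\Ric(v_\nu,v_\nu)-1 .
\]
We have $R\le1$ on $B_0(x_\nu,L_\nu)\times(-\infty,0]$. By noncollapsing, a subsequence converges smoothly to an ancient $\kappa$-solution with $R\le1$, and $v_\nu\to v$ with $\Ric(v,v)\ge A^{-1}$.

Fix $\theta>0$. By \eqref{eq:H}, interior estimates and uniqueness, $H_\theta^\nu$ converges to the tensor $H_\theta$ of the limit. Since $H^\nu_\theta\le H^\nu_{\theta_\nu}$ for large $\nu$, we get $\Rm(H_\theta)(v,v)\le A$. This holds for every $\theta>0$, contradicting Lemma \ref{lem:diverge}.
\end{proof}

\begin{lemma}\label{lem:super}
Given $\delta\in(0,1)$, there are positive constants $\sigma,L,C_2$, depending only on $n,\kappa,\delta$, and a smooth symmetric tensor $W$ on $M\times(-\infty,0]$ with the following property. If $R(\cdot,t)\le1$ on $B_t(x,L)$, then at $(x,t)$
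\[
g\le W\le C_2\,g,\qquad \cP W>\sigma(R-\delta)W .
\]
\end{lemma}

\begin{proof}
Let $\eta=\delta^2/(4n(4n+3))$, and take $\theta,L$ from Lemma \ref{lem:uniform} with $A=\eta^{-1}$. Put
\[
Y:=Rg+\eta\,(\theta^{-1}\Ric-H_\theta)+\eta g .
\]
At the points in question, $\eta g\le Y\le(2+\theta^{-1})g$. Using \eqref{eq:basic}, \eqref{eq:H} and $\Box R=2|\Ric|^2$, we find
\[
\cP Y\ge\tfrac2nR^2g-2R\,\Ric+2\eta\,\Rm(H_\theta)-3\eta\,\Ric .
\]
If $R\le2n\eta$, we discard the third term. If $R\ge2n\eta$, we use
\[
\eta\,\Rm(H_\theta)\ge\eta R\,\Rm(H_\theta)\ge R\,\Ric-\eta Rg\ge R\,\Ric-\tfrac1{2n}R^2g .
\]
In both cases, $\cP Y\ge\frac1nR^2g-(4n+3)\eta\,\Ric$.

Let $s=(2+\theta^{-1})^{-1}$ and $W=\Ric+sY$. Then $s\eta g\le W\le2g$ and $\Ric\le W$. Therefore
\[
\cP W=s\,\cP Y\ge\frac s{2n}\Big(R^2-\frac{\delta^2}2\Big)W>\frac{s\delta}{2n}(R-\delta)W .
\]
It remains to divide $W$ by $s\eta$.
\end{proof}

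The solution of $\cP h=0$ which equals $\Theta(-\Lambda)$ at time $-\Lambda$ is
\[
\hat\Theta(t):=g(t)+2(t+2\Lambda)\Ric_{g(t)} .
\]
Note that $\hat\Theta(t)\le2\Lambda\,\Theta(t)$ for $t\in[-\Lambda,-1]$. In the next lemma, it is essential that the ratio of the two radii does not depend on $\Lambda$.

\begin{lemma}\label{lem:gauss}
There are $c,r_0>0$, depending only on $n,\kappa,\Lambda$, with the following property. Suppose that \eqref{eq:quad} holds and $r\ge r_0$. Let $h$ solve $\cP h=0$ on $M\times[-\Lambda,-1]$, with $0\le h\le\hat\Theta$ and $h(-\Lambda)=0$ on $B_{-\Lambda}(p,2r)$. Then $h(t)\le e^{-cr^2}g(t)$ on $B_t(p,r)$ for all $t\in[-\Lambda,-1]$.
\end{lemma}

\begin{proof}
We work on the compact set $\Omega=\{(x,t):-\Lambda\le t\le-1,\ d_t(p,x)\le2r\}$, with $r$ large. By the monotonicity of $R$ and of distances, $R(\cdot,t)\le C_0(1+d_t(p,\cdot))^2$ for $t\le-1$. Thus $R\le R_0:=16C_0r^2$ on $B_t(p,3r)$, and $h<bg$ on $\Omega$, where $b:=2+4\Lambda R_0$.

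\textit{Step 1:} We construct two barriers. Choose $\delta=\delta(n,\Lambda)\in(0,1)$ such that $\delta R_0\Lambda\le r^2/(64\Lambda)$. We apply Lemma \ref{lem:super} to the flow rescaled by $R_0$, scale back, and multiply by $e^{\sigma\delta R_0(t+\Lambda)}$. For large $r$, this gives a tensor $W$ on $\Omega$ with
\begin{equation}\label{eq:W}
\cP W>\sigma RW,\qquad g\le W\le C_2\,e^{\sigma r^2/(64\Lambda)}g .
\end{equation}

Let $u=\phi(d_t(p,\cdot))$, where $\phi$ is a fixed smooth function such that $0\le\phi'\le1$, $\phi$ is constant on $[0,2]$, and $\phi(s)=s$ for $s\ge4$. Since $R\le4C_0$ on $B_t(p,1)$, Lemma 8.3(a) in \cite{Per02} gives $\Box u\ge-C_3$ with $C_3=C_3(n)$. Also $|\nabla u|\le1$. Both inequalities hold in the sense of upper barriers. Put $\alpha=r/(4\Lambda)$, which we may assume is at least $C_3$, and
\[
U:=\exp\big(\alpha(u-2r)+2\alpha^2(t+\Lambda)\big).
\]
Then $\Box U\ge0$ in the same sense. Moreover, $U\ge1$ where $d_t(p,\cdot)=2r$, and $U\le e^{-r^2/(8\Lambda)}$ where $d_t(p,\cdot)\le r$.

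\textit{Step 2:} We claim that
\[
\Phi_y:=b\,e^{\sigma y}W+b\,e^{-2y}Ug-h>0\quad\text{on $\Omega$, for every $y\in\R$.}
\]
This holds at $t=-\Lambda$, where $h=0$. It holds on the lateral boundary, since one of $e^{\sigma y}$ and $e^{-2y}$ is at least $1$. It holds on all of $\Omega$ when $|y|$ is large.

If the claim fails, there is a first time at which $\Phi_y(v,v)=0$ for some $y$ and some unit vector $v$ at an interior point. We may replace $U$ near this point by a smooth upper barrier. Minimality in $y$ gives $\sigma e^{\sigma y}W(v,v)=2e^{-2y}U$. Minimality in space and time, together with $\Rm(\Phi_y)\ge0$, gives $(\cP\Phi_y)(v,v)\le0$. On the other hand, by \eqref{eq:basic} and \eqref{eq:W},
\[
b^{-1}(\cP\Phi_y)(v,v)>\sigma e^{\sigma y}R\,W(v,v)-2e^{-2y}U\,\Ric(v,v)=2e^{-2y}U\,\big(R-\Ric(v,v)\big)\ge0 .
\]
This contradiction proves the claim.

\textit{Step 3:} Take $y=-r^2/(32\Lambda)$. On $B_t(p,r)$ we obtain
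\[
h\le b\,\big(C_2e^{-\sigma r^2/(64\Lambda)}+e^{-r^2/(16\Lambda)}\big)g .
\]
Since $b$ grows only quadratically in $r$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
We may assume that $r_0\ge\Lambda^{1/2}$. Let $r_j=2^jr_0$. Choose smooth functions $\chi_j:M\to[0,1]$ which vanish on $B_{-\Lambda}(p,2r_j)$ and equal $1$ outside $B_{-\Lambda}(p,4r_j)$. Let $h_j$ be the bounded solution of $\cP h_j=0$ with $h_j(-\Lambda)=\chi_j\Theta(-\Lambda)$. Since $h$ is bounded, the inequality
\[
\pm h\le(1+4r_0)^6\,\hat\Theta+\Lambda^{-3}\sum_{j=0}^J(9r_j)^6\,h_j
\]
holds at time $-\Lambda$ if $J$ is large. It therefore holds for all $t\in[-\Lambda,-1]$.

At a point $(x,t)$, we use $h_j\le\hat\Theta$ if $r_j\le d_t(p,x)$, and Lemma \ref{lem:gauss} otherwise. Summation gives $\pm h\le(C(n,\kappa,\Lambda)+C\Lambda^{-3}d_t(p,x)^6)\,\hat\Theta$. Since $\hat\Theta\le2\Lambda\Theta$, this completes the proof.
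\end{proof}

\section{The Parabolic Lichnerowicz Equation on Generalized Cylinders}

Let $N$ and $G$ be as in Theorem \ref{main}, and let $g_j$ be the metric of curvature $1$ on $S^{m_j}$. The model flow on $N\times\R^k$ is
\[
\bar g(t)=\sum_{j=1}^l2(m_j-1)|t|\,g_j+|dz|^2 .
\]
Its potential is $|z|^2/(4|t|)$ plus a constant. Let $\{K_a\}$ be the family of all rotation fields
\[
(2(m_j-1))^{-1/2}(x_\alpha\partial_\beta-x_\beta\partial_\alpha),\qquad 1\le\alpha<\beta\le m_j+1,
\]
of the factors $S^{m_j}\subset\R^{m_j+1}$. We write $I_j$ for the set of indices $a$ belonging to the $j$-th factor. The average of a tensor field $T$ over $G$ is denoted by $T^{\av}$.

Consider the Casimir operator $\cC=-\sum_a\Lie_{K_a}^2$ on tensor fields. It is elliptic, self-adjoint and nonnegative on each slice $N\times\{z\}$, and its kernel consists of the $G$-invariant tensors. On a round sphere, the Lichnerowicz Laplacian on tensors of any type is minus the Casimir operator. With our normalization, this gives
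\begin{equation}\label{eq:casimir}
\Delta_{L,\bar g(t)}=\Delta_z-|t|^{-1}\cC .
\end{equation}
Let $\cE$ be the space of tensors $\sum_{i,j}\psi_{ij}\,g_j$ on $N$, where each $\psi_{ij}$ is a first spherical harmonic on the factor $S^{m_i}$.

\begin{lemma}\label{lem:spectrum}
Every nonzero eigenvalue of $\cC$ is larger than $\frac12$. Every symmetric $(0,2)$-tensor on $N$ which is an eigentensor with eigenvalue in $(0,1]$ lies in $\cE$.
\end{lemma}

\begin{proof}
An irreducible representation of $SO(m+1)$ with highest weight $(\lambda_1,\lambda_2,\dots)$ contributes
\[
\frac1{2(m-1)}\sum_s\lambda_s(\lambda_s+m+1-2s)
\]
to the eigenvalue. If the representation is nontrivial, this is at least $\frac m{2(m-1)}>\frac12$. If $\lambda_1\ge2$, it is at least $\frac{m+1}{m-1}>1$.

An irreducible $G$-module of eigentensors with eigenvalue in $(0,1]$ is therefore trivial for all factors of $G$ except one, say the $i$-th, and it has $\lambda_1=1$ for that factor. Its elements have the form $\chi+\sum_j\psi_jg_j$, where $\chi$ is a tracefree symmetric tensor on $S^{m_i}$ and the $\psi_j$ are functions on $S^{m_i}$. The representation of $SO(m_i)$ on tracefree symmetric tensors has a weight with an entry equal to $2$, so it does not occur in the restriction of a representation with $\lambda_1=1$. By Frobenius reciprocity, $\chi=0$. Spherical harmonics of degree $d$ have $\lambda_1=d$, so each $\psi_j$ has degree one.
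\end{proof}

For $\Lambda\ge4$, put $\omega(z):=(1+\Lambda^{-1/2}|z|)^6$.

\begin{proposition}\label{prop:modes}
There are $\gamma\in(0,\frac12]$ and $C$, depending only on $n$, with the following property. Let $q$ be a solution of $\partial_tq=\Delta_{L,\bar g(t)}q$ on $N\times\R^k\times[-\frac\Lambda2,-1]$, of polynomial growth, with $q^{\av}=0$. Suppose that for each $z$, the mean value of $|q(-\frac\Lambda2)|^2_{\bar g(-\Lambda/2)}$ over $N\times\{z\}$ is at most $\omega(z)^2$. Then $q(-1)=q_0+q_1$, where $q_0(\cdot,z)\in\cE$ for each $z$ and, with respect to $\bar g(-1)$,
\[
|q_0|\le C\Lambda^{1/2}\omega,\qquad \sum_{s=0}^3\big(|\nabla^s\partial_zq_0|+|\nabla^sq_1|\big)\le C\Lambda^{-\gamma}\omega .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:casimir} and uniqueness for solutions of polynomial growth,
\[
q(-1)=(\Lambda/2)^{-\cC}\,e^{(\Lambda/2-1)\Delta_z}\,q(-\Lambda/2).
\]
Split $q$ into its parts with two, one, and no indices along $N$. Measured with $\bar g(-1)$, their $L^2$-norms on $N\times\{z\}$ at time $-\frac\Lambda2$ are at most $C\Lambda\omega$, $C\Lambda^{1/2}\omega$ and $C\omega$, respectively. The Euclidean heat operator preserves these bounds up to a constant, and each $z$-derivative gains a factor $\Lambda^{-1/2}$. On the sum of the eigenspaces with eigenvalue at least $c$, the operator $(\Lambda/2)^{-\cC}$ maps $L^2(N)$ to $C^3(N)$ with norm at most $C(n,c)\Lambda^{-c}$.

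Let $c_0>\frac12$ be the least nonzero eigenvalue of $\cC$, and let $c_1$ be the least eigenvalue larger than $1$. Define $q_0$ to be the spectral component in $(0,1]$ of the first part of $q(-1)$. It takes values in $\cE$ by Lemma \ref{lem:spectrum}. It is bounded by $C\Lambda^{1-c_0}\omega$, and its $z$-derivatives are bounded by $C\Lambda^{1/2-c_0}\omega$. The rest of the first part, the second part, and the third part are bounded, along with their derivatives, by $C\Lambda^{1-c_1}\omega$, $C\Lambda^{1/2-c_0}\omega$ and $C\Lambda^{-c_0}\omega$. We may take $\gamma=\min\{c_0-\frac12,\,c_1-1,\,\frac12\}$.
\end{proof}

For a family $T=(T_a)$ of tensor fields of the same type, define
\[
\cA T:=-\cC^{-1}\sum_a\Lie_{K_a}T_a ,
\]
where $\cC$ is inverted slice by slice on tensors with average zero. This operator plays the role of the Lie brackets in the Neck Improvement Theorem of \cite{Bre20,BN23}. It is bounded in the $L^2$-norm of each slice, uniformly in $t$, because $\sum_a\|\Lie_{K_a}S\|^2=\langle\cC S,S\rangle$. It maps families of solutions of the parabolic Lichnerowicz equation to solutions. Finally, for a tensor $S$ and a family of vector fields $X=(X_a)$,
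\begin{equation}\label{eq:A}
\cA\big((\Lie_{K_a}S)_a\big)=S-S^{\av},\qquad \cA\big((\Lie_{X_a}\bar g)_a\big)=\Lie_{\cA X}\,\bar g .
\end{equation}
The second identity holds because the map $X\mapsto\Lie_X\bar g$ is $G$-equivariant.

\section{The Symmetry Improvement Theorem}

From now on, $(M,g(t))$ satisfies the hypotheses of Theorem \ref{main}. Let $\cZ_r=N\times\{|z|<r\}$. Fix a small constant $\delta_0=\delta_0(n)$. The constant $\rho\ge100$ in the next definition will be chosen in Theorem \ref{thm:improve}.

\begin{definition}\label{def:sym}
An \emph{$\eps$-symmetry at time $t<0$} consists of an embedding $\varphi:\cZ_\rho\to M$ and bounded vector fields $V_a$ on $M$ with the following properties:
\begin{itemize}
\item $\big\||t|^{-1}\varphi^*g(t)-\bar g(-1)\big\|_{C^3(\cZ_\rho)}\le\delta_0$ and $p_t\in\varphi(\cZ_1)$.
\item $V_a=\varphi_*K_a$ on $\varphi(\cZ_\rho)$.
\item $\pm\Lie_{V_a}g(t)\le\eps\,\big(1+|t|^{-1/2}d_t(p_t,\cdot)\big)^6\,\Theta(t)$ on $M$.
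\end{itemize}
\end{definition}

For a metric $g$ on $\cZ_r$ and $i<j$, put
\[
f_{ij}[g]:=\sum_{a\in I_i,\ b\in I_j}\Rm_g(K_a,K_b,K_a,K_b),\qquad f[g]:=\sum_{i<j}f_{ij}[g].
\]
The \emph{mixed curvature} of an $\eps$-symmetry is
\[
\mu:=\int_{\cZ_1}f\big[|t|^{-1}\varphi^*g(t)\big]\,d\mathrm{vol}_{\bar g(-1)} .
\]
It satisfies $0\le\mu\le C(n)$. If $l=1$, then $\mu=0$, and Steps 6 and 7 below are not needed. Both definitions are invariant under parabolic rescaling.

\begin{theorem}[Symmetry Improvement Theorem]\label{thm:improve}
There are constants $\Lambda,\rho\ge100$ and $C_*,T_*,\eps_*>0$ with the following property. Let $t\le-T_*$ and $0<\eps\le\eps_*$. Given an $\eps$-symmetry at time $\Lambda t$ with mixed curvature $\mu$, there is an $\eps'$-symmetry at time $t$, with mixed curvature $\mu'$, such that:
\begin{enumerate}
\item[(i)] $\eps'=\min\{\Lambda^{3/5}\eps,\ \frac12\eps+C_*\mu'\}$.
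\item[(ii)] If $\eps\le2C_*\mu$, then $\mu'\ge\Lambda^{2/3}\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
We choose $C_*$, then $\Lambda$, and then $\rho$, all depending only on $n$ and $\kappa$. Consider sequences $t_\nu\to-\infty$ and $\eps_\nu\to0$, together with $\eps_\nu$-symmetries $(\varphi,V_a)$ at the times $\Lambda t_\nu$. It suffices to prove the conclusion for all large $\nu$ in a subsequence. We pass to subsequences freely and usually omit the index $\nu$.

The constants $C,c>0$ depend only on $n$ and $\kappa$. The constants $C(\Lambda)$ may also depend on $\Lambda$, but not on $\rho$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\nu\to\infty$, with $\Lambda$ and $\rho$ fixed.

We rescale so that $t_\nu$ becomes $-1$. By hypothesis, we can identify larger and larger subsets of $N\times\R^k$ with subsets of $M$ in such a way that $g(t)\to\bar g(t)$ smoothly on compact sets. The points $p_{-1}$, $p_{-\Lambda/2}$ and $p_{-\Lambda}$ converge to points of $N\times\{0\}$. In particular, their mutual distances are at most $C\Lambda^{1/2}$ at all times in $[-\Lambda,-1]$. \\

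\textit{Step 1:} We evolve the vector fields. Let $V_a(t)$, $t\in[-\Lambda,-1]$, solve \eqref{eq:vector} with $V_a(-\Lambda)=V_a$. By \eqref{eq:lie} and Proposition \ref{prop:weighted} with $p=p_{-1}$,
\begin{equation}\label{eq:far}
\pm\Lie_{V_a(t)}g(t)\le\eps\,\big(C(\Lambda)+C\Lambda^{-2}d_t(p_{-1},\cdot)^6\big)\,\Theta(t)\quad\text{on } M .
\end{equation}
Fix a compact subset of $N\times\R^k$. For large $\nu$, interior estimates show that on this set
\[
|\nabla\Lie_{V_a(t)}g(t)|\le C(\Lambda)\,(t+\Lambda)^{-1/2}(1+|z|)^6\,\eps .
\]
Integrating the second equation in \eqref{eq:lie}, we obtain there
\begin{equation}\label{eq:drift}
|V_a(t)-V_a(-\Lambda)|\le C(\Lambda)(1+|z|)^6\,\eps .
\end{equation}

The tensors $\eps^{-1}\Lie_{V_a(t)}g(t)$ converge smoothly for $t\in(-\Lambda,-1]$. The limits $h_a(t)$ solve the parabolic Lichnerowicz equation on $N\times\R^k$ and have polynomial growth. We also apply Proposition \ref{prop:weighted}, after rescaling, to the interval $[-\Lambda,-\frac\Lambda2]$ and the point $p_{-\Lambda/2}$. The ratio of the endpoints is now $2$, so
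\begin{equation}\label{eq:half}
|h_a(-\Lambda/2)|_{\bar g(-\Lambda/2)}\le C\omega,
\end{equation}
with a constant that does not depend on $\Lambda$. \\

\textit{Step 2:} We identify the limit of the given embeddings. After stretching the variable $z$ by $\Lambda^{1/2}$, the map $\varphi$ is defined on $\cZ_{\rho\sqrt\Lambda}$, and $\varphi^*g(-\Lambda)$ is $\delta_0$-close to $\bar g(-\Lambda)$ in the scale-invariant $C^3$-norm. The maps $\varphi$ are therefore bounded in $C^4$, and they converge in $C^3$ to an embedding $\varphi_\infty$ into $N\times\R^k$.

Since $\eps\to0$, the metric $\varphi_\infty^*\bar g(-\Lambda)$ is $G$-invariant. By Schur's lemma, every $G$-invariant metric on $\cZ_r$ has the form
\begin{equation}\label{eq:warped}
g_B+\sum_je^{2u_j(z)}g_j ,
\end{equation}
where $g_B$ is a metric on the ball, and its Ricci tensor has the same block form. The Ricci eigenvalues of $\varphi_\infty^*\bar g(-\Lambda)$ lie in $\{0,\frac1{2\Lambda}\}$. Since $\delta_0$ is small, the eigenspace for $\frac1{2\Lambda}$ is $TN$. Thus $\varphi_\infty$ preserves $TN$ and its orthogonal complement, and
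\[
\varphi_\infty(x,z)=(\iota(x),\zeta(z)).
\]
The radii in \eqref{eq:warped} are determined by the Einstein constant of the slices, so $\iota$ is an isometry of the model. We change our identification by this isometry and assume that $\iota=\mathrm{id}$.

The differential of $\zeta$ is almost orthogonal, and $\zeta$ vanishes at a point with $|z|\le\Lambda^{1/2}$. Hence the image of $\varphi_\infty$ contains $\cZ_{0.9\rho\sqrt\Lambda}$, and $\varphi_\infty(\cZ_{\sqrt\Lambda})$ is compactly contained in $\cZ_{3\sqrt\Lambda}$. \\

\textit{Step 3:} We replace $\varphi$ by a chart with bounds on all derivatives. We claim that there are embeddings $\Psi$ of $\cZ_{\rho\sqrt\Lambda/2}$, converging smoothly to the identity, such that for each $s$ and all large $\nu$
\begin{equation}\label{eq:chart}
\Psi^*V_a(-1)=K_a+\eps X_{a,\nu},\qquad |\nabla^sX_{a,\nu}|\le C(\Lambda,s)(1+|z|)^6 .
\end{equation}

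We view $F=\varphi^{-1}$ as a map into the vector space $\bigoplus_j\R^{m_j+1}\oplus\R^k$, on which $K_a$ is a linear map. We have $dF(V_a(-\Lambda))=K_aF$. By \eqref{eq:drift},
\begin{equation}\label{eq:equiv}
|dF(V_a(-1))-K_aF|\le C(\Lambda)(1+|z|)^6\,\eps .
\end{equation}
Let $\eta\ge0$ be a smooth cutoff function with $\eta(0)=1$, supported in a small neighborhood of $0$ which depends only on $n$. For $g=g(-1)$ define
\[
(S_gF)(x):=\frac{\int\eta(d_g(x,y)^2)F(y)\,d\mathrm{vol}_g(y)}{\int\eta(d_g(x,y)^2)\,d\mathrm{vol}_g(y)} .
\]
This construction is natural under diffeomorphisms. Differentiating along the flow of $V=V_a(-1)$ gives
\[
d(S_gF)(V)-K_aS_gF=S_g\big(dF(V)-K_aF\big)+\frac d{d\tau}\Big|_{\tau=0}S_{g+\tau\Lie_Vg}\,F .
\]
Both operators on the right have smooth kernels, and the second one annihilates constants. By \eqref{eq:equiv}, \eqref{eq:far} and interior estimates, the $s$-th derivatives of the right hand side are bounded by $C(\Lambda,s)(1+|z|)^6\eps$.

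Let $\tilde F$ be the composition of $S_gF$ with the radial projection onto $N\times\R^k$. The projection is equivariant, so $d\tilde F(V)-K_a\tilde F$ satisfies the same bounds. On $\cZ_{0.8\rho\sqrt\Lambda}$, the maps $\tilde F$ converge smoothly to an equivariant map $\tilde F_\infty$ whose $s$-th derivatives are bounded by $C(n,s)$ for $s\ge1$. The first and second derivatives of $\varphi_\infty^{-1}$ are bounded by $C(n)$. Hence, if the support of $\eta$ is small enough, $\varphi_\infty\circ\tilde F_\infty$ is $C^1$-close to the identity. In particular, $\tilde F_\infty$ is an embedding with uniformly invertible differential. The maps $\Psi=\tilde F^{-1}\circ\tilde F_\infty$ satisfy \eqref{eq:chart}.

From now on we use $\Psi$ to identify $\cZ_{\rho\sqrt\Lambda/2}$ with a subset of $M$. We may assume that $X_{a,\nu}\to X_a$ smoothly. \\

\textit{Step 4:} We construct the new embedding. In Steps 4--6, we write $g=g(-1)$ and $\bar g=\bar g(-1)$. By \eqref{eq:chart}, $\Lie_{K_a}g=O(\eps)$ with all derivatives. Hence $\eps^{-1}(g-g^{\av})$ converges smoothly to a tensor $\tilde q$ with $\tilde q^{\av}=0$, and
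\[
h_a(-1)=\Lie_{K_a}\tilde q+\Lie_{X_a}\bar g .
\]
Put $q(t)=\cA h(t)$, which is defined on all of $N\times\R^k$. By \eqref{eq:A},
\[
q(-1)=\tilde q+\Lie_{\cA X}\,\bar g .
\]
By \eqref{eq:half}, Proposition \ref{prop:modes} applies to $C^{-1}q$. We write $q(-1)=q_0+q_1$ accordingly, with $q_0=\sum_{i,j}\psi_{ij}g_j$, where the $\psi_{ij}$ depend on $z$.

The diagonal terms of $q_0$ come from conformal vector fields. Indeed, for
\[
\xi:=-\sum_j\frac1{4(m_j-1)}\nabla^{g_j}\psi_{jj},
\]
the tensor $\Lie_\xi\bar g$ equals $\sum_j\psi_{jj}g_j$ plus terms which are linear in $\partial_z\psi_{jj}$. Therefore
\begin{equation}\label{eq:split}
q(-1)=\Lie_\xi\bar g+q'+q'',\qquad q':=\sum_{i\ne j}\psi_{ij}\,g_j,\qquad \sum_{s=0}^2|\nabla^sq''|\le C\Lambda^{-\gamma}\omega .
\end{equation}
Both $q'$ and $q''$ have average zero.

Let $Z=\cA X-\xi$, and let $\varphi'$ be the flow of $Z$ for time $\eps$, restricted to $\cZ_{3\rho}$. Then, with all derivatives,
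\begin{equation}\label{eq:new}
\varphi'^*g=g^{\av}+\eps(q'+q'')+o(\eps),\qquad \varphi'^*V_a(-1)=K_a+\eps\big(X_a+[Z,K_a]\big)+o(\eps).
\end{equation}
By \eqref{eq:chart} and Proposition \ref{prop:modes},
\begin{equation}\label{eq:diff}
|X_a+[Z,K_a]|\le C(\Lambda)(1+|z|)^6 .
\end{equation}

Put $A:=\sup_{N\times\{0\}}|q'|$, so that $A\le C\Lambda^{1/2}$. For $|z|\le\Lambda^{1/2}$ we have $|q'|\le A+C\Lambda^{-\gamma}|z|$. For $|z|\ge\Lambda^{1/2}$ we have $|q'|\le C\Lambda^{-5/2}|z|^6$. Since $\cE$ is finite-dimensional, \eqref{eq:split} and \eqref{eq:new} give
\begin{equation}\label{eq:near}
|\Lie_{K_a}\varphi'^*g|\le C(A+\Lambda^{-\gamma})(1+|z|)^6\,\eps\quad\text{on }\cZ_{2\rho}.
\end{equation}

\textit{Step 5:} We glue. Let $\chi(z)$ be a cutoff function which equals $1$ on $\cZ_\rho$, has compact support in $\cZ_{2\rho}$, and satisfies $|d\chi|\le C/\rho$. We transplant it to $M$ by $\varphi'$ and set
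\[
V_a':=\chi\,\varphi'_*K_a+(1-\chi)V_a(-1).
\]
These are bounded vector fields. The tensor $\Lie_{V'_a}g$ is the sum of $\chi\Lie_{\varphi'_*K_a}g$, of $(1-\chi)\Lie_{V_a(-1)}g$, and of a term containing $d\chi$. The first term is controlled by \eqref{eq:near}. The other two are supported where $d:=d_{-1}(p_{-1},\cdot)\ge\rho/2$. The second is controlled by \eqref{eq:far}. By \eqref{eq:new} and \eqref{eq:diff}, the third has norm at most $C(\Lambda)\rho^5\eps$.

We now choose $\rho$ so large, depending on $\Lambda$, that the last two terms are bounded by $C\Lambda^{-2}d^6\eps\,\Theta(-1)$. For large $\nu$, the pair $(\varphi'|_{\cZ_\rho},V_a')$ is then an $\eps''$-symmetry at time $-1$, with
\begin{equation}\label{eq:eps}
\eps''=C(A+\Lambda^{-\gamma})\,\eps .
\end{equation}
Let $\mu'$ be its mixed curvature. \\

\textit{Step 6:} We bound $A$ in terms of $\mu'$. Let $v$ and $w$ be tangent to $S^{m_i}$ and $S^{m_j}$, where $i\ne j$. The first variation of $\Rm(v,w,v,w)$ at $\bar g$ in the direction $q'$ is
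\[
-\tfrac12(\nabla^2_{v,v}q')(w,w)-\tfrac12(\nabla^2_{w,w}q')(v,v)=\tfrac12(\psi_{ij}+\psi_{ji})\,g_i(v,v)\,g_j(w,w).
\]
By \eqref{eq:split} and \eqref{eq:new}, it follows that on $\cZ_1$
\[
\big|f_{ij}[\varphi'^*g]-f_{ij}[g^{\av}]-c_{ij}(\psi_{ij}+\psi_{ji})\,\eps\big|\le C\Lambda^{-\gamma}\eps,\qquad c_{ij}=\frac{m_im_j}{8(m_i-1)(m_j-1)} .
\]
The function $f_{ij}[g^{\av}]$ is constant on each slice. The function $f_{ij}[\varphi'^*g]$ is nonnegative, so its integral over a slice controls its inner product with any first spherical harmonic. We test against these harmonics and integrate over $|z|<1$. Since $|\partial_zq'|\le C\Lambda^{-\gamma}$ there, we obtain
\begin{equation}\label{eq:amplitude}
A\eps\le C\mu'+C\Lambda^{-\gamma}\eps .
\end{equation}

\textit{Step 7:} We show that
\begin{equation}\label{eq:growth}
\mu'\ge c\Lambda^{3/4}\mu-o(\eps).
\end{equation}
We work on $\cZ_{20\sqrt\Lambda}\times[-\Lambda,-1]$. By \eqref{eq:far}, \eqref{eq:drift} and \eqref{eq:chart}, both $V_a(t)-K_a$ and $\Lie_{V_a(t)}g(t)$ are $O(\eps)$ in $C^0$. Hence $\Lie_{K_a}g(t)=O(\eps)$ in the Sobolev space $H^{-1}$, uniformly in $t$. This tensor is also bounded in every $C^s$. By interpolation, it is $O(\eps^{3/4})$ with all spatial derivatives on $\cZ_{10\sqrt\Lambda}$, and the same is then true of $g(t)-g^{\av}(t)$.

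When we expand the curvature of $g$ about $g^{\av}$ and average over $G$, the linear term drops out. Consequently,
\[
\partial_tg^{\av}=-2\Ric_{g^{\av}}+O(\eps^{3/2})
\]
with all spatial derivatives, and the sectional curvature of $g^{\av}$ is at least $-O(\eps^{3/2})$.

Write $g^{\av}$ in the form \eqref{eq:warped}, and take all operators with respect to $g^{\av}$. The formula for the Ricci tensor of a warped product gives
\[
\Box u_j=-(m_j-1)e^{-2u_j}+O(\eps^{3/2})
\]
with all spatial derivatives. Moreover, $2(m_j-1)e^{-2u_j}\to|t|^{-1}$ and $\nabla u_j\to0$. A plane spanned by a unit vector $e$ in the base and a vector in the $j$-th sphere has curvature $-\nabla^2u_j(e,e)-du_j(e)^2$. A plane spanned by vectors in the $i$-th and the $j$-th sphere, $i\ne j$, has curvature
\[
\sigma_{ij}:=-\langle\nabla u_i,\nabla u_j\rangle .
\]
Thus the Hessian on the base satisfies $\nabla_B^2u_j\le O(\eps^{3/2})$, and $\sigma_{ij}\ge-O(\eps^{3/2})$. It follows that
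\begin{align*}
\langle\nabla^2u_i,\nabla^2u_j\rangle&=\langle\nabla_B^2u_i,\nabla_B^2u_j\rangle+\sum_{s\ne i,j}m_s\sigma_{is}\sigma_{js}-\big(m_i|\nabla u_i|^2+m_j|\nabla u_j|^2\big)\sigma_{ij}\\
&\ge-o(1)\,|\sigma_{ij}|-O(\eps^{3/2}).
\end{align*}
By the Bochner formula,
\begin{align*}
\Box\sigma_{ij}&=2\langle\nabla^2u_i,\nabla^2u_j\rangle+\big(2(m_i-1)e^{-2u_i}+2(m_j-1)e^{-2u_j}\big)\sigma_{ij}+O(\eps^{3/2})\\
&\ge\frac7{4|t|}\,\sigma_{ij}-O(\eps^{3/2}).
\end{align*}

Let $\sigma=\sum_{i<j}\sigma_{ij}$. For a suitable constant $B$ independent of $\nu$, the function $|t|^{7/4}\sigma+B(t+\Lambda+1)\eps^{3/2}$ is a nonnegative supersolution of the heat equation. It depends only on $z$ and $t$. On such functions, the Dirichlet heat kernel of $\cZ_{10\sqrt\Lambda}$ converges to that of a Euclidean ball. Hence
\begin{equation}\label{eq:harnack}
\inf_{\cZ_1}\sigma(\cdot,-1)\ge c\,\Lambda^{7/4}\mean_{\cZ_{3\sqrt\Lambda}}\sigma(\cdot,-\Lambda)-o(\eps).
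\end{equation}

It remains to compare the two sides with $\mu'$ and $\mu$. Note that $f_{ij}[g^{\av}(t)]=(m_im_j+o(1))\,t^2\sigma_{ij}$. Since $q'+q''$ has average zero, \eqref{eq:new} gives
\[
\mu'=\int_{\cZ_1}f[g^{\av}(-1)]\,d\mathrm{vol}_{\bar g(-1)}+o(\eps)\ge c\inf_{\cZ_1}\sigma(\cdot,-1)-o(\eps).
\]
At time $-\Lambda$, the expression $\Rm(v,w,v,w)$ is a nonnegative polynomial in $(v,w)$. On bounded sets, its gradient is therefore bounded by a constant times its square root. Since $V_a(-\Lambda)=K_a+O(\eps)$, we obtain
\[
\Rm(V_a,V_b,V_a,V_b)\le2\,\Rm(K_a,K_b,K_a,K_b)+O(\eps^2)
\]
at that time. Together with the description of $\varphi_\infty$ in Step 2, this implies
\[
\mu\le C\Lambda^{-1}\mean_{\cZ_{3\sqrt\Lambda}}f[g(-\Lambda)]+o(\eps)\le C\Lambda\mean_{\cZ_{3\sqrt\Lambda}}\sigma(\cdot,-\Lambda)+o(\eps).
\]
Now \eqref{eq:growth} follows from \eqref{eq:harnack}. \\

\textit{Conclusion:} By \eqref{eq:eps}, \eqref{eq:amplitude} and the bound $A\le C\Lambda^{1/2}$,
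\[
\eps''\le\min\{C\Lambda^{1/2}\eps,\ C\Lambda^{-\gamma}\eps+C_*\mu'\},
\]
where $C_*$ depends only on $n$ and $\kappa$. We choose $\Lambda$ so large that $C\Lambda^{1/2}\le\Lambda^{3/5}$, $C\Lambda^{-\gamma}\le\frac12$ and $c\Lambda^{3/4}\ge\Lambda^{2/3}+1$. An $\eps''$-symmetry is an $\eps'$-symmetry for every $\eps'\ge\eps''$, so (i) holds. If $\eps\le2C_*\mu$, then for large $\nu$ the error term in \eqref{eq:growth} is at most $\mu$. This gives (ii).
\end{proof}

\section{Rotational Symmetry of Ancient $\kappa$-Solutions}

In this section we prove Theorem \ref{main} and its corollaries. We fix the constants of Theorem \ref{thm:improve}.

\begin{lemma}\label{lem:start}
Given $\eps_0>0$, there is an $\eps_0$-symmetry at every sufficiently negative time.
\end{lemma}

\begin{proof}
Fix $r\ge\rho$. By hypothesis, for $t\to-\infty$ there are embeddings $\varphi:\cZ_{3r}\to M$ with $p_t\in\varphi(\cZ_1)$ and $|t|^{-1}\varphi^*g(t)\to\bar g(-1)$. Let $V_a=\varphi_*(\chi K_a)$, where $\chi(z)$ equals $1$ on $\cZ_r$, vanishes outside $\cZ_{2r}$, and satisfies $|d\chi|\le C/r$. Then $|\Lie_{V_a}g(t)|\le C/r+o(1)$. It suffices to take $r$ large.
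\end{proof}

The next argument is a discrete dichotomy in the spirit of Merle and Zaag \cite{MZ98}.

\begin{proposition}\label{prop:iterate}
For every $\eps>0$, there is an $\eps$-symmetry at time $-T_*$.
\end{proposition}

\begin{proof}
Let $\eps_0>0$ be small. By Lemma \ref{lem:start}, there is an $\eps_0$-symmetry at time $-\Lambda^JT_*$ for some integer $J$. Theorem \ref{thm:improve} produces $\eps_j$-symmetries at the times $-\Lambda^{J-j}T_*$, with mixed curvatures $\mu_j$, for as long as $j\le J$ and $\eps_{j-1}\le\eps_*$. We claim that
\begin{equation}\label{eq:claim}
\eps_j\le C\eps_0^{1/10},
\end{equation}
where $C$ is independent of $j$, $J$ and $\eps_0$. If $\eps_0$ is small enough, the claim shows that the construction reaches $j=J$ and that $\eps_J\le\eps$.

The claim is clear as long as the sequence $\eps_j$ is nonincreasing. Let $j_0$ be the first index with $\eps_{j_0}>\eps_{j_0-1}$. By (i), we have $\frac12\eps_{j_0-1}<C_*\mu_{j_0}$, and hence $\eps_{j_0}\le2C_*\mu_{j_0}$. By (i), (ii) and induction, the ratio $\eps_j/\mu_j$ is multiplied by at most $\Lambda^{3/5-2/3}=\Lambda^{-1/15}$ at each later step. Since $\mu_j\le C(n)$, we obtain for $s\ge0$
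\[
\eps_{j_0+s}\le C\Lambda^{-s/15}\qquad\text{and}\qquad\eps_{j_0+s}\le\Lambda^{3(s+1)/5}\eps_0 .
\]
The geometric mean of these two bounds, with weights $\frac9{10}$ and $\frac1{10}$, is \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g=g(-T_*)$, and take $\eps_\nu$-symmetries $(\varphi_\nu,V_{a,\nu})$ at time $-T_*$ with $\eps_\nu\to0$. A subsequence of the $\varphi_\nu$ converges in $C^3$ to an embedding $\varphi:\cZ_\rho\to M$. On its image, $V_{a,\nu}\to\varphi_*K_a$ locally uniformly. Moreover, $\Lie_{V_{a,\nu}}g\to0$ locally uniformly on $M$.

Let $D$ be a smooth, bounded, connected domain containing $\varphi(\cZ_1)$. A Killing field on $D$ which vanishes on an open set is zero. Hence Korn's inequality takes the form
\[
\|V\|_{H^1(D)}\le C(D)\big(\|\Lie_Vg\|_{L^2(D)}+\|V\|_{L^2(\varphi(\cZ_1))}\big).
\]
It follows that the $V_{a,\nu}$ converge in $H^1_{\mathrm{loc}}(M)$ to Killing fields which extend $\varphi_*K_a$. These satisfy the commutation relations of the $K_a$ on an open set, and therefore everywhere.

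Since $g$ is complete, these Killing fields generate an isometric action of the universal cover of $G$. On $\varphi(\cZ_\rho)$ it is the standard action. An isometry which is the identity on an open set is the identity, so the action descends to an effective action of $G$. Principal orbits are dense, so the principal orbit is $N$. Finally, the isometry group of $g(t)$ does not depend on $t$, by forward and backward uniqueness for complete Ricci flows with bounded curvature \cite{CZ06,Kot10}.
\end{proof}

Corollary \ref{cor:cyl} follows from Theorem \ref{main} and Lemma \ref{lem:unique}. In the setting of Corollary \ref{cor:four}, Lemma \ref{lem:four} and Corollary \ref{cor:cyl} show that the universal cover is $SO(m+1)$-symmetric, with principal orbit $S^m$, for some $m\in\{2,3,4\}$. The standard subgroup $SO(3)$ then has principal orbit $S^2$.

\appendix

\section{Auxiliary Results on Asymptotic Shrinkers}

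\begin{lemma}\label{lem:integral}
Suppose that an ancient $\kappa$-solution is a product flow $M_1\times M_2$, where $M_1$ is nonflat and $M_2$ may be a point. Let $\mathsf K$ be the heat kernel of $M_1$ and $R_1$ its scalar curvature. Then, for every $y\in M_1$ and $t\le0$,
\[
\int_{-\infty}^t\int_{M_1}\mathsf K(y,t;\cdot,s)\,R_1\,d\mathrm{vol}_{g(s)}\,ds=\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $t=0$. The reduced distance of the product is the sum $\ell_1+\ell_2$ of the reduced distances of the factors. Hence every asymptotic shrinker is a product of shrinkers $\bar M_1\times\bar M_2$, with potentials $\lim\ell_1$ and $\lim\ell_2$. Perelman's inequality
\[
|s|\,(2\Delta\ell_j-|\nabla\ell_j|^2+R_j)+\ell_j-\dim M_j\le0
\]
holds weakly on each factor, and in the limit equality holds for the sum. So each potential is normalized.

If $\bar M_1$ were flat, it would be the Gaussian soliton. By Fatou's lemma and monotonicity, the reduced volume of $M_1$ would then be identically $1$, and $M_1$ would be flat. Thus $\bar M_1$ is nonflat for every asymptotic shrinker. By Proposition \ref{prop:perelman}(ii) and (iii), the inner integral is therefore at least $c/|s|$ for some $c>0$ and all sufficiently negative $s$.
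\end{proof}

We use two known results on shrinkers.
\begin{enumerate}
\item[(a)] A complete, weakly PIC2 gradient shrinking soliton has the form $(N'\times\R^{k'})/\Gamma$, where $N'$ is a compact, simply connected symmetric space \cite{MW17,LN20}. The group $\Gamma$ preserves the potential. Hence it acts freely on $N'\times\{0\}$ and is finite.
\item[(b)] A complete gradient shrinking soliton which is sufficiently close to $S^m\times\R^k$, on a sufficiently large ball about a minimum point of its potential, is isometric to $S^m\times\R^k$. For $k\ge1$ see \cite{CM25} or \cite{BL26}. For $k=0$ this follows from \cite{BS09}.
\end{enumerate}

\begin{lemma}\label{lem:unique}
Let $N$ be as in Theorem \ref{main}, and suppose that $N\times\R^k$ is an asymptotic shrinker of an ancient $\kappa$-solution. If $l=1$ or the flow is weakly PIC2, then it is the only asymptotic shrinker.
\end{lemma}

\begin{proof}
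We first note that $N\times\R^k$ is isolated among the pointed asymptotic shrinkers. If $l=1$, this is (b). In the weakly PIC2 case, (a) leaves only finitely many possible universal covers, and they are distinguished by their curvature tensors. So a nearby asymptotic shrinker is $(N\times\R^k)/\Gamma$. Comparing the volumes of a large ball about the base point shows that $\Gamma$ is trivial.

Two sequences of times with bounded ratio give the same asymptotic shrinkers, because the limits are self-similar. If there were a second asymptotic shrinker, we could therefore find integers $j_\nu\to\infty$ such that the times $-2^{j_\nu}$ give $N\times\R^k$, while the times $-2^{j_\nu+1}$ give a different limit. These two sequences have bounded ratio, a contradiction.
\end{proof}

\begin{lemma}\label{lem:four}
Every asymptotic shrinker of a simply connected, strictly PIC2, four-dimensional ancient $\kappa$-solution is $S^4$, $S^3\times\R$ or $S^2\times\R^2$.
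\end{lemma}

\begin{proof}
By the soul theorem and \cite{BS09}, $M$ is diffeomorphic to $\R^4$ or $S^4$. Write the shrinker as in (a). If $k'=0$, it is diffeomorphic to $M$, and hence is the round $S^4$. Otherwise it is a quotient of $S^3\times\R$ or of $S^2\times\R^2$, and we must show that $\Gamma$ is trivial.

In the first case, $M$ contains arbitrarily fine quotient necks with central leaf $S^3/\Gamma$. In a complete, strictly PIC2 manifold, the fundamental group of such a leaf injects into the fundamental group of the manifold \cite[Theorems A.1 and A.2]{Bre18}. So $\Gamma$ is trivial.

In the second case, a nontrivial $\Gamma$ would give a smooth embedding of $\R\mathbb P^2$ into $S^4$ with flat normal bundle, and hence with normal Euler number $0$. By the Whitney--Massey theorem \cite{Mas69}, this number must be $\pm2$.
\end{proof}

\end{document}
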